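# A single mirror determines Lawson's genus two minimal surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed embedded minimal surface of genus two in $S^3$ is the Lawson surface $\xi_{2,1}$ as soon as it has one mirror symmetry with disconnected fixed set. Equivalently, up to congruence the three-dimensional hemisphere contains exactly one embedded free boundary minimal pair of pants. In every genus $g\ge2$ we show that $\xi_{g,1}$ is the only hyperelliptic minimal doubling of the equator. In particular, it is determined by the topological type of an action of a group of order four. Along the way we verify Yau's first eigenvalue conjecture for all mirror-symmetric doublings of the equator.

## 1. Introduction

How far do topology and symmetry determine an embedded minimal surface? Carlotto, Schulz and Wiygul [CSW] showed that in the Euclidean ball they do not determine it. They contrast this with the situation in $S^3$, where the Lawson surfaces [L] are determined by their topology and symmetry group. The best uniqueness results known to me are the following.

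* In $S^3$, topology alone suffices in genus zero (Almgren [A]) and genus one (Brendle [B]).
* For free boundary surfaces in the ball, it suffices for discs (Nitsche [N]) and annuli. The annulus case is due to Chodosh–Gianocca [CG] and Parise–Zhu [PZ], building on Fraser–Schoen [FS]. The paper [PZ] also treats annuli in the hemisphere.
* In genus $g\ge 2$, Kapouleas–Wiygul [KW] and Kusner–Lü–Wang [KLW] characterize $\xi_{g,1}$ using symmetry groups whose order grows with $g$. Espinar–Pérez [EP] characterize $\xi_{2,1}$ using a group of order $16$.

It is a well-known open problem whether $\xi_{2,1}$ is the only embedded minimal surface of genus two in $S^3$. We settle it in the presence of one suitable symmetry of order two.

**Theorem A.** *Let $\Sigma\subset S^3$ be a closed embedded minimal surface of genus two. Suppose $\Sigma$ is invariant under reflection in a great sphere which meets it in more than one curve. Then $\Sigma$ is congruent to $\xi_{2,1}$.*

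*Equivalently, every embedded free boundary minimal surface in the hemisphere with genus zero and three boundary components is congruent to half of $\xi_{2,1}$.*

The second formulation has no symmetry hypothesis. To my knowledge it is the first case of negative Euler characteristic, in the sphere, the hemisphere or the ball, in which topology alone is shown to determine an embedded minimal surface.

Call a closed embedded minimal surface of positive genus in $S^3$ a **doubling** if it is invariant under reflection in a great sphere and its two halves have genus zero.

**Theorem B.** *Every hyperelliptic doubling of genus $g\ge2$ is congruent to $\xi_{g,1}$. In particular, this holds for every closed embedded minimal surface of genus $g$ with two orthogonal mirrors whose common great circle meets it in $2g+2$ points.*

Hyperellipticity cannot be dropped, as the tetrahedral genus three surface of Karcher–Pinkall–Sterling [KPS] shows. The proof also gives a sharp eigenvalue inequality.

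**Corollary C.** *Let $\mathbb Z_2^2$ act on the surface of genus $g\ge2$ as these two reflections act on $\xi_{g,1}$. Every smooth invariant metric satisfies $\lambda_1\cdot\mathrm{Area}\le 2\,\mathrm{Area}(\xi_{g,1})$, with equality only if it is homothetic to $\xi_{g,1}$.*

The first step is the following case of Yau's conjecture.

**Theorem D.** *Every doubling has $\lambda_1=2$, and its first eigenspace is spanned by the four coordinate functions.*

This was known for doublings with further symmetries [CS, KM] and for those built by eigenvalue optimization [KKMS]. Our proof uses radial projection and a divergence-free tensor. That method is due to Chodosh–Gianocca, who treat genus zero surfaces in the Euclidean ball (see the account in [PZ, §1]). The main new work begins in Section 4.

**Outline.** After reducing to two mirrors (§3), we find $2g+1$ symmetric area-decreasing deformations of *every* solution (§4). Two of them are Möbius motions, and the other $2g-1$ exactly fill the symmetric Teichmüller space. So every solution is a strict local maximum of the conformal first eigenvalue (§5). Two different solutions would be separated by a mountain pass. We show that the pass cannot degenerate and is itself a solution of smaller area (§§6–8).

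I do not treat genus two surfaces without a mirror, or with a mirror meeting them in a single curve.

**Notation.** Write $|\Sigma|$ for area and $\mathcal E(f)=\int|\nabla f|^2$. For a measure $m$ with bounded density, $\lambda_1(m)$ is the infimum of $\mathcal E(f)/\int f^2dm$ over $f$ with $\int f\,dm=0$. Let $R_i$ be the reflection $x_i\mapsto -x_i$ of $\mathbb R^4$.

## 2. The first eigenvalue of a doubling

The following lemma is Cheng's argument [C].

**Lemma 2.1.** *Let $P$ be a sphere, or a genus zero half of a closed surface with a reflection. Let $f\not\equiv0$ solve a smooth second order linear elliptic equation. In the second case assume that $f$ and the equation are invariant under the reflection. Suppose $\{f>0\}$ and $\{f<0\}$ are connected in $P$.*

*Then $f$ has no interior zero with $df=0$, and $f|_{\partial P}$ has no zero of order at least three. Consequently a vector space of such solutions has dimension at most three.*

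*Proof.* At a zero, $f=\operatorname{Re}(cw^k)+O(|w|^{k+1})$ in an isothermal coordinate, with $c\ne0$. At a boundary point we may take $\partial P$ to be the real axis, and then $c$ is real.

In either forbidden case, four short segments of $P$ leave the point with alternating signs of $f$. Join the two positive ones inside $\{f>0\}$ and the two negative ones inside $\{f<0\}$. This gives two closed curves in a planar surface that cross exactly once, which is impossible. The dimension bound follows by evaluating $(f,df)$ at an interior point. ∎

**Lemma 2.2.** *Let $T$ be a finite measure on the round sphere $(S^2,\gamma)$ with values in nonnegative symmetric tensors. Suppose $\int\langle\nabla Y,dT\rangle=0$ for all smooth vector fields $Y$. Then*
$$Q_T(\varphi)=\int\langle d\varphi\otimes d\varphi-\varphi^2\gamma,\,dT\rangle$$
*has index at most one on $C^\infty(S^2)$.*

*Proof.* Average $T$ over $SO(3)$ against a smooth approximate identity and add $\varepsilon\gamma$. The resulting forms converge to $Q_T$ on each smooth function. So we may assume that $T$ is smooth, positive definite and divergence-free.

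Put $T_s=(1-s)\gamma+sT$ and let $\mu_1<\mu_2\le\cdots$ be the eigenvalues of $-\operatorname{div}(T_s\nabla\cdot)-\operatorname{tr}T_s$. Testing with constants gives $\mu_1<0$. The three linear functions lie in the kernel, because they satisfy $\nabla^2f=-f\gamma$.

The set of $s\in[0,1]$ with $\mu_2=0$ is closed and contains $0$. At such an $s$, Courant's theorem and Lemma 2.1 give $\mu_5>0$. For nearby $s$ we still have $\mu_1<0<\mu_5$ and a kernel of dimension at least three, so $\mu_2=0$. The set is therefore open and contains $1$. ∎

We will twice use the following identity. Suppose $X=w\Pi$ is a vector-valued solution of $\Delta X+qX=0$ with Neumann boundary condition, where $w=|X|$. Testing the equation with $h^2X$ gives
$$\int|\nabla(wh)|^2-q\,(wh)^2=\int w^2\big(|\nabla h|^2-|\nabla\Pi|^2h^2\big).\tag{2.1}$$

*Proof of Theorem D.* Let the reflection be $R_4$, let $P=\Sigma\cap\{x_4\ge0\}$, and let $\nu$ be the unit normal and $A$ the second fundamental form. The surface meets the mirror orthogonally, since otherwise $R_4$ would fix a tangent plane pointwise, and hence all of $\Sigma$.

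By Ros's two-piece theorem [R], every great sphere cuts $\Sigma$ into exactly two connected pieces. So Lemma 2.1 applies on $P$ to each nonzero linear combination of the components of $X=(x_1,x_2,x_3)$. At interior points it says that $X$ and its two partial derivatives are independent. Hence $\Pi=X/|X|$ is a local diffeomorphism there, and
$$\nu_4\neq0\quad\text{where } x_4\ne0.\tag{2.2}$$

On $\partial P$ the map $\Pi$ is the inclusion. By Lemma 2.1 each boundary curve has nowhere vanishing geodesic curvature $A(e,e)$ in $S^2$, where $e$ is its unit tangent. Along the geodesic of $P$ normal to the boundary, the signed distance from $\Pi$ to that curve has first derivative $0$ and second derivative $-A(e,e)$. So $\Pi$ maps a collar homeomorphically onto the side opposite to the curvature vector.

Glue to each boundary circle of $P$ the disc of $S^2$ on the other side. We obtain a local homeomorphism from a closed connected surface to $S^2$, which must be a homeomorphism. Thus $\Pi$ is injective on $P$.

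With $w=|X|$, define $T$ by $\int\langle k,dT\rangle=\int_Pw^2\operatorname{tr}(\Pi^*k)$ for $2$-tensors $k$. Testing $\Delta X+2X=0$ with $w\,(Y\circ\Pi)$ shows that $T$ satisfies the hypothesis of Lemma 2.2. By (2.1),
$$\int_P|\nabla f|^2-2f^2=Q_T(\varphi)\qquad\text{for } f=w\,(\varphi\circ\Pi).$$
These $f$ include all smooth functions supported in the interior, and they attain all smooth boundary values. So they are dense in $H^1(P)$.

Therefore $0$ is the only $R_4$-even eigenvalue below $2$. By Courant's theorem and Lemma 2.1, the even eigenspace for $2$ has dimension three. Odd eigenfunctions are Dirichlet eigenfunctions of $P$, and the positive function $x_4$ spans the lowest Dirichlet eigenspace. ∎

## 3. Reduction to two mirrors

Let $\Phi_a$, $a\in B^4$, be the standard Möbius dilations of $S^3$, with $\Phi_0=\mathrm{id}$. We use two classical facts [LY, MR].

* (Hersch.) For a conformal immersion $X$ and a measure $m$ with bounded density, some $a$ satisfies $\int\Phi_a\circ X\,dm=0$. Hence $\lambda_1(m)\int dm\le2\,\mathrm{Area}(\Phi_a\circ X)$. If $X$ is equivariant and $m$ is invariant under a group of isometries, $a$ can be taken fixed by the group. The same holds for branched covers of $S^2$.
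* If $\Sigma$ is minimal and not totally geodesic, then $|\Phi_a\Sigma|<|\Sigma|$ for $a\neq0$.

**Lemma 3.1** (Montiel–Ros). *Every conformal diffeomorphism between two doublings is the restriction of an isometry of $S^3$.*

*Proof.* View the doublings as conformal embeddings $X,X'$ of one Riemann surface. By Theorem D and the facts above, $\mathrm{Area}(X)\le\mathrm{Area}(\Phi_aX')\le\mathrm{Area}(X')$. By symmetry equality holds. So $a=0$, and the components of $X'$ are first eigenfunctions for the metric of $X$.

The two metrics therefore agree, and $X'=MX$ for a matrix $M$. The quadratic form $|Mx|^2-|x|^2$ vanishes on each hyperplane $\nu(p)^\perp$. There are infinitely many of these, so $M$ is orthogonal. ∎

Put $G=\langle R_3,R_4\rangle$, $C=\{x_3=x_4=0\}\subset S^3$ and $n=g+1$. Let $\mathcal S_g$ be the set of $G$-invariant closed embedded minimal surfaces of genus $g$ that meet $C$ in $2n$ points. It contains $\xi_{g,1}$, suitably placed [L].

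For $\Sigma\in\mathcal S_g$, the quotient by $R_3R_4$ is a sphere by Riemann–Hurwitz, and $R_4$ induces a reflection of this sphere. So
$$D=\Sigma\cap\{x_3,x_4\ge0\}\cong\Sigma/G$$
is a disc. The $2n$ points of $\Sigma\cap C$, which we call **corners**, cut $\partial D$ into arcs. These alternate between **3-arcs**, where $x_3=0$, and **4-arcs**, where $x_4=0$. Each half of $\Sigma$ consists of two copies of $D$ glued along alternate arcs. Thus $\Sigma$ is hyperelliptic and is a doubling for both mirrors.

**Lemma 3.2.** *Every hyperelliptic doubling of genus $g\ge2$ is congruent to an element of $\mathcal S_g$.*

*Proof.* Let the reflection be $R_4$. By Lemma 3.1 the hyperelliptic involution is an ambient isometry $\iota$. It has at least six fixed points and acts as $-1$ on their tangent planes. So it is the half-turn about a great circle.

It commutes with $R_4$, so $\iota e_4=\pm e_4$. If $\iota e_4=e_4$, it restricts to an orientation-preserving involution of a planar half of $\Sigma$ with at least $g+1\ge3$ fixed points. This is impossible. Hence $\iota e_4=-e_4$, and in suitable coordinates $\iota=R_3R_4$. ∎

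## 4. A lower bound for the symmetric index

The second variation of area is $Q(f)=Q_0(f)-2\int f^2$, where $Q_0(f)=\int|\nabla f|^2-|A|^2f^2$. The components of $\nu$ lie in the kernel of $Q_0$. On $\Sigma\in\mathcal S_g$, the functions $\nu_1$ and $\nu_2$ are $G$-invariant.

**Proposition 4.1.** *Let $\Sigma\in\mathcal S_g$. There is a space $E$ of smooth $G$-invariant functions, of dimension $2n-1$ and containing $\nu_1,\nu_2$, on which $Q$ is negative definite.*

*Proof.* It suffices to show that $Q_0\le0$ on a subspace of $H^1(D)$ of dimension $2n-1$. We can then span $E$ by invariant eigenfunctions of $-\Delta-|A|^2$ with nonpositive eigenvalues. Write $N=\nu_1+i\nu_2=|N|e^{i\theta}$.

*Step 1: the zeros of $N$.* We have $|N|=1$ at the corners. A zero on an open 3-arc would give $\nu=\pm e_4$, contradicting $x\cdot\nu=0$. The same applies to 4-arcs. So $N\ne0$ on $\partial D$.

Let $K=(0,0,-x_4,x_3)$. In the interior of $D$, $N$ vanishes exactly where $\nu$ is parallel to $K$, that is, where the tangential part $K^\top$ vanishes.

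Let $p_i$ be such a point. Since $A$ is the real part of a holomorphic quadratic differential,
$$\nu=\nu(p_i)+M_i(w^{d_i})+O(|w|^{d_i+1})$$
in a conformal coordinate $w$, where $d_i\ge1$ and $M_i:\mathbb C\to T_{p_i}\Sigma$ is a real linear isomorphism. Projection of $T_{p_i}\Sigma$ to the $(x_1,x_2)$-plane is also an isomorphism, so $N$ winds $\pm d_i$ times around $p_i$.

This projection sends $K^\top$ to $-(K\cdot\nu)N$. Moreover $K^\top=(x_3^2+x_4^2)\nabla\arg(x_3+ix_4)$ is divergence-free, so its interior zeros are saddles. Its index at $p_i$ is therefore $-d_i$. It has index $1$ at each corner and no other zeros on the mirrors. The Poincaré–Hopf theorem on $\Sigma$ gives $2n-4\sum d_i=4-2n$, that is,
$$\textstyle\sum_{i=1}^r d_i=n-1,\tag{4.1}$$
where $r$ is the number of zeros.

*Step 2: a stream function.* By (2.2) for both mirrors, $\nu_3$ and $\nu_4$ do not vanish inside $D$. Their signs are opposite, because $x_3\nu_3+x_4\nu_4=0$ at $p_1$. Hence $K\cdot\nu\neq0$ inside $D$. Up to orientation, the Jacobian of $N$ is $\frac12|A|^2K\cdot\nu$, so it does not change sign.

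The form $*(\nu_1d\nu_2-\nu_2d\nu_1)=|N|^2*d\theta$ is closed, and it vanishes along $\partial D$ by the Neumann condition. Write it as $\pm d\Psi$ with $\Psi=0$ on $\partial D$. (Parise–Zhu [PZ] use the analogous function for the position vector of an annulus.) The Laplacian of $\Psi$ is $\pm2$ times the Jacobian of $N$. Choose the sign so that $\Psi$ is superharmonic, and hence positive inside $D$.

By Step 1, each $p_i$ is an isolated critical point and a strict local maximum of $\Psi$. On a small level curve around it, $\theta$ is strictly monotone with total change $2\pi d_i$. Away from the $p_i$, $\theta$ is constant on gradient lines of $\Psi$, and $\operatorname{div}(|N|^{-2}\nabla\Psi)=0$. So every other interior critical point is an isolated saddle. At a saddle, $k\ge2$ ascending gradient lines alternate with $k$ descending ones, and $\theta$ has the same value on all of them.

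By superharmonicity, every component of a regular superlevel set $\{\Psi\ge s\}$, $s>0$, is a disc. Computing its Euler characteristic for small $s$ gives
$$\textstyle\sum_{\text{saddles}}(k-1)\le r-1.\tag{4.2}$$

*Step 3: test functions.* For each $i$ choose a trigonometric polynomial $h_i(\theta)$ with frequencies $j/d_i$, $0\le j\le d_i$. These form a space of dimension $2d_i+1$, and
$$\int_0^{2\pi d_i}(h_i'^2-h_i^2)\,d\theta\le0.$$
Put $h=h_i(\theta)$ near $p_i$. Extend $h$ downwards through the levels of $\Psi$, keeping it constant on gradient lines.

The extension stays continuous past a saddle exactly when $h$ has the same value on the $k$ ascending lines. This imposes at most $k-1$ linear conditions. By (4.1) and (4.2), the choices that pass every saddle form a space of dimension at least
$$\textstyle\sum(2d_i+1)-(r-1)=2n-1.$$

For these choices $h$ is bounded, locally Lipschitz away from the $p_i$, and satisfies $|\nabla h|\le c|\nabla\theta|$. Thus $|\nabla(|N|h)|\le c'|\nabla N|$, so $|N|h\in H^1(D)$.

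Almost every point lies on a gradient line running from some $p_i$ down to level $0$. Also $|d\theta\wedge d\Psi|=|N|^2|\nabla\theta|^2dA$. So (2.1) gives, on $D$,
$$Q_0(|N|h)=\sum_i\Psi(p_i)\int_0^{2\pi d_i}(h_i'^2-h_i^2)\,d\theta\le0.\qquad∎$$

## 5. Every solution is a strict local maximum

Let $S$ be the smooth $G$-surface underlying the elements of $\mathcal S_g$. Its invariant conformal structures are described by the space $\mathcal T$ of discs with $2n$ labelled boundary points, modulo Möbius maps. This is a manifold of dimension $2n-3$.

We use two standard facts from Teichmüller theory. The class in $\mathcal T$ of an invariant metric depends smoothly on the metric. A variation of the metric is trivial in $\mathcal T$ to first order exactly when it is a conformal change plus the Lie derivative along an invariant vector field.

For $\tau\in\mathcal T$, let $\Lambda(\tau)$ be the supremum of $\lambda_1(m)$ over invariant probability measures with bounded density.

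**Proposition 5.1.** *Let $\Sigma\in\mathcal S_g$ have class $\tau_0$. There are arbitrarily small closed balls $U\subset\mathcal T$ around $\tau_0$ with $\sup_{\partial U}\Lambda<2|\Sigma|$.*

*Proof.* For small $f\in E$, let $\Sigma_f$ be the normal graph of $f$ and let $\tau(f)$ be its class. Put $E_0=\operatorname{span}(\nu_1,\nu_2)$.

We claim that $\ker d\tau\subset E_0$. If $d\tau(f)=0$, there is an equivariant vector field $V$ along $\Sigma$ with normal part $f$ that changes the metric conformally to first order. The last two components of $\int_\Sigma V$ vanish by symmetry.

The map $a\mapsto\int_\Sigma(a-(a\cdot x)x)$ is positive definite. So for some $a\in\mathbb R^2\times\{0\}$ the field $V'=V-(a-(a\cdot x)x)$ has mean zero. It is still conformal. For conformal variations the second variations of area and energy agree (cf. [FS]). By Theorem D,
$$Q(f-a\cdot\nu)=\int_\Sigma|\nabla V'|^2-2|V'|^2\ge0 .$$
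Since $Q$ is negative definite on $E$, we get $f=a\cdot\nu$. This proves the claim.

A complement $E_1$ of $E_0$ in $E$ has dimension $2n-3$. So $\tau:E_1\to\mathcal T$ is a local diffeomorphism at $0$.

Consider $\mathcal A(a,f)=|\Phi_a\Sigma_f|$ for $a\in B^2\times\{0\}$ and small $f\in E_1$. The origin is a critical point whose Hessian is $Q$ on $E$. So $\mathcal A\le|\Sigma|-c(|a|^2+|f|^2)$ near the origin.

For $a\ne0$ we have $\mathcal A(a,0)<|\Sigma|$. As $|a|\to1$, $\limsup\mathcal A\le4\pi<|\Sigma|$ uniformly in small $f$. Indeed, the embedded surfaces $\Sigma_f$ have uniformly bounded area ratios and blow up to planes of multiplicity one.

Hence $\sup_a\mathcal A(a,f)$ is uniformly less than $|\Sigma|$ on every small sphere in $E_1$. By Hersch's inequality, $\Lambda(\tau(f))\le2\sup_a\mathcal A(a,f)$. ∎

## 6. Forces at the corners

Fix an invariant conformal structure on $S$. Call a map $X=(Z,x_3,x_4):S\to\mathbb R^k\times\mathbb R^2$ **admissible** if it is equivariant, with $G$ acting trivially on $\mathbb R^k$, and $x_3,x_4\ge0$ on $D$. Call it an **eigenmap** if, in addition, it is a harmonic map into the unit sphere and $\lambda_1(m)=1$ for $m=|\nabla X|^2dA$. We identify measures with their densities, so that $\Delta X+mX=0$.

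Let $\zeta$ be a conformal coordinate in which $D$ is locally the upper half-plane, and let $y_j$ be a corner. Then $\sqrt{\zeta-y_j}$ is a smooth coordinate on $S$. Suppose $X$ is admissible, and harmonic into the sphere near this corner. If the 3-arc lies to the left of $y_j$, then
$$x_3\sim\alpha_j\operatorname{Re}\sqrt{\zeta-y_j},\qquad x_4\sim\beta_j\operatorname{Im}\sqrt{\zeta-y_j},$$
and we define the **force** $\rho_j=\alpha_j^2-\beta_j^2$. If the 3-arc lies to the right, exchange $\operatorname{Re}$ and $\operatorname{Im}$ and put $\rho_j=\beta_j^2-\alpha_j^2$. By the Hopf lemma $\alpha_j>0$ unless $x_3\equiv0$, and likewise for $\beta_j$.

On $S$ we have $dZ=0$ at the corners. So the Hopf differential $q=4X_\zeta\cdot X_\zeta$ has at most a simple pole at $y_j$, with residue $\rho_j/4$.

Transport $X$ and the corners by the flow of a vector field $v$ on $D$ that is tangent to the boundary and supported where $X$ is harmonic. The energy on $D$ changes at the rate $-2\operatorname{Re}\int q\,\bar\partial v$. Since $q$ is real on the boundary, Cauchy's formula gives for the energy on $S$
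$$\dot{\mathcal E}(X)=\pi\sum_j\rho_j\,v(y_j).\tag{6.1}$$

**Blow-up principle.** Consider admissible harmonic maps on a connected relatively open subset of the closed half-plane. Suppose no two corners have the same limit in this set, and the energy measures converge to a measure without atoms.

Reflect across the boundary, and use the coordinate $\sqrt{\zeta-y_j}$ at corners. Then $\varepsilon$-regularity [SU] gives smooth local bounds for $m$. Divide $x_3$, if it is nonzero, by its value at a fixed interior point. The interior and boundary Harnack inequalities then give smooth subsequential convergence to a positive solution. The coefficients $\alpha_j$ converge too, to positive limits. The same holds for $x_4$. If the energy tends to zero, the limits are harmonic.

We also record that, on any shrinking sequence of balls whose doubles have energy tending to zero, $\varepsilon$-regularity gives
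$$m\le o(1)\operatorname{dist}(\cdot,\text{corners})^{-2},\tag{6.2}$$
provided the balls are centred at corners.

**Lemma 6.1.** *Let $y_1<\dots<y_k$, with $k\ge3$ odd, cut $\mathbb R$ alternately into 3-arcs and 4-arcs. For $i=3,4$ let $h_i\ge0$ be harmonic in the upper half-plane and continuous on its closure, with Dirichlet condition on the $i$-arcs and Neumann condition on the others. Suppose $h_3,h_4$ are not both zero, and define $\rho_j$ as above. If $\sum\rho_j=0$, then $\sum y_j\rho_j>0$.*

*Proof.* We may assume that $(-\infty,y_1)$ is a 3-arc. Apply reflection and Bôcher's theorem in the coordinate $\zeta^{-1/2}$. Positivity then gives $|\nabla h_i|=O(|\zeta|^{-1/2})$ at infinity. So $\partial_\zeta h_i\cdot\prod(\zeta-y_j)^{1/2}$ extends by reflection to a polynomial of degree at most $l=(k-1)/2$.

By Rolle's theorem this polynomial vanishes in each of the $l$ bounded Neumann intervals. Therefore
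$$4(\partial_\zeta h_3)^2+4(\partial_\zeta h_4)^2=\frac{a\prod_{i=1}^l(\zeta-u_i)^2-b\prod_{i=1}^l(\zeta-v_i)^2}{\prod_j(\zeta-y_j)},$$
where $a,b\ge0$ are not both zero and $y_{2i-1}<u_i<y_{2i}<v_i<y_{2i+1}$. Expanding at infinity gives $\sum\rho_j=4(a-b)$. If $a=b$, the next term gives $\sum y_j\rho_j=8a\sum(v_i-u_i)>0$. ∎

## 7. Corners do not collide

Realize $D$ as the unit disc with corners $e^{it_j}$, and compute forces in the coordinate $\zeta=-i\log z$. Let
$$\mathcal K_\delta=\Big\{t\in\mathbb R^{2n}:\ \textstyle\sum t_j=0,\ \ t_{j+1}-t_j\ge\delta\text{ for all }j\Big\},\qquad t_{2n+1}=t_1+2\pi .$$
This set is compact and convex.

**Proposition 7.1.** *For each $c_0>0$ there is $\delta_0>0$ with the following property. Let $\delta<\delta_0$ and $t\in\mathcal K_\delta$. Let $X$ be an eigenmap for $t$ with $c_0\le\mathcal E(X)\le16\pi$, and suppose*
$$\textstyle\sum_j\rho_j(t_j'-t_j)\le0\quad\text{for all }t'\in\mathcal K_\delta.\tag{7.1}$$
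*Then all $\rho_j$ vanish.*

*Proof.* Suppose there are counterexamples with $\delta\to0$. We pass to subsequences freely, so that all ratios considered converge in $[0,\infty]$. The symbols $\ll,\lesssim,\asymp$ refer to this sequence.

*Step 1: multipliers and normalization.* Möbius maps of the disc preserve energy. So by (6.1), $\sum\rho_jv(t_j)=0$ for $v=1,\cos,\sin$.

Call an arc *active* if it has length $\delta$. By (7.1) there are multipliers $s_j\ge0$, vanishing unless the arc $[t_j,t_{j+1}]$ is active, such that
$$\sum\rho_jv_j=-\sum s_j(v_{j+1}-v_j)\quad\text{for all periodic sequences }(v_j).\tag{7.2}$$
By assumption $s=\sum s_j>0$. Taking $v_j=e^{it_j}$ gives
$$\textstyle\sum s_je^{it_j}=0.\tag{7.3}$$

Choose $o\in D$ such that the Möbius map sending $o$ to $0$ moves the centre of mass of $m$ to $0$. We call the disc before this map the *old picture*, and the disc after it the *new picture*.

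In the new picture the limit of $m$ has no atoms. Indeed, an atom together with mass elsewhere would contradict $\lambda_1(m)=1$, by a logarithmic cutoff function. A single Dirac mass must sit at the centre. It is excluded by the same cutoff, extended oddly across a mirror.

A *valley* is a string of consecutive arcs whose old lengths are all $\asymp\ell$, while both neighbouring arcs have old length $\gg\ell$. Its corners are the endpoints of its arcs. Distinct valleys are disjoint, and every active arc lies in a valley. Any string that is much shorter than both its neighbours contains a valley, namely around its shortest arc.

Call a valley *light* if its old distance from $o$ is $\gg\ell$. Near a light valley the Möbius map is asymptotically affine at scale $\ell$, and it sends that scale to one tending to zero. So a light valley is a valley in the new picture too. The energy within any bounded multiple of its size tends to zero.

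By (7.3), for any unit complex number $p$, at least a third of $s$ is carried by indices with $\operatorname{Re}(e^{it_j}\bar p)\le\frac12$. Hence some active arc with $s_j\asymp s$ has old distance $\gtrsim1$ from $o$. It lies in a light valley $V_0$.

*Step 2: light valleys.* Blow up at a light valley, dividing $x_3$ and $x_4$ by one common constant. We obtain harmonic limits $h_3,h_4$, not both zero.

The neighbouring arcs are inactive. So (7.2) gives $\sum\rho_j=0$ and $\sum t_j\rho_j\le0$, summing over the corners of the valley. By Lemma 6.1 the number of corners is even. Thus the two neighbouring arcs have the same type.

Suppose they are 4-arcs. At the first corner (7.2) gives $\rho_j\ge0$, that is, $\alpha_j\le\beta_j$. Let $\hat x_3,\hat x_4$ be the values of $x_3,x_4$ at distance $\ell$ above that corner. The blow-up principle yields
$$\hat x_3\lesssim\hat x_4.\tag{7.4}$$
In particular $x_4\not\equiv0$. Each multiplier in a valley is a partial sum of its forces. So if the valley is $V_0$, we also have
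$$\delta s\lesssim\hat x_4^{\,2}.\tag{7.5}$$
If the neighbours are 3-arcs, the indices 3 and 4 are exchanged.

*Step 3: a nearest exposed corner.* Call a corner *exposed* if it belongs to no light valley. Exposed corners exist. Otherwise, by Step 2, all arcs of one type would shrink to points in the new picture. Logarithmic cutoffs vanishing on these arcs, extended oddly across them, would then contradict $\lambda_1(m)=1$.

Choose a light valley $V$ and an exposed corner $c$ at minimal new distance $d$ from each other.

*Claim (a): all other corners have new distance $\gtrsim d$ from $c$.*

Otherwise the set $J$ of corners at new distance $\ll d$ from $c$ has at least two elements. A round half-annulus of modulus tending to infinity separates $J$ from $o$ and from all other corners. By invariance of cross-ratios, in the old picture one of its two complementary pieces has diameter much smaller than its distance from the other.

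If this is the piece containing $J$, then $J$ contains a light valley. If it is the piece containing $o$, then $J$ contains $V_0$. Both cases contradict the minimality of $d$.

*Claim (b): if $c$ is an endpoint of an active arc, then we may take $V=V_0$, changing $d$ by a factor $1+o(1)$. Moreover, near $c$ the new scale $d$ is comparable to the old scale $\delta$.*

In this case $c$ lies in a valley $V'$ of size $\asymp\delta$ which is not light. Rescale the old picture at $V'$ by $1/\delta$, in a half-plane coordinate. The corners of $V'$ have distinct limits, all other corners tend to $\infty$, and $o$ stays bounded.

The new distance from a real point $y$ to $\infty$ is $2\operatorname{Im}o/|y-o|$. This is $\ll\operatorname{Im}o$ on all light valleys. It is $\gtrsim\operatorname{Im}o$ at every corner of $V'$, and $\asymp\operatorname{Im}o$ for at least one of them. Minimality gives $d\asymp\operatorname{Im}o$ and $|c-o|\asymp1$. So the derivative of the Möbius map at $c$ is $\asymp d$. This proves (b), and in that case we take $V=V_0$.

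*Step 4: growth between $V$ and $c$.* Work in the new picture, in a half-plane coordinate of bounded distortion near $V$ and $c$, with the first corner of $V$ at $0$. Now let $\ell\ll d$ denote the new size of $V$. By symmetry assume that its neighbours are 4-arcs. Put $u(r)=x_3(ir)$ and $v(r)=x_4(ir)$. We claim that
$$u(d)\ll v(d)\quad\text{and}\quad v(\ell)\ll v(d).\tag{7.6}$$

Take any sequence $r$ with $\ell\ll r\ll d$. All corners within distance $O(r)$ of $0$ lie in light valleys whose neighbours are 4-arcs. After rescaling by $1/r$, these valleys shrink to finitely many points.

If $x_3\not\equiv0$, then $x_3/u(r)$ converges to a positive harmonic function with Neumann condition away from these points. Its reflection is a positive harmonic function on a finitely punctured plane, hence constant. Thus $u(2r)/u(r)\to1$.

For $x_4$ we need a Hardy inequality. Let $f$ vanish on the 4-arcs and be supported within distance $O(r)$ of $0$, and let $y$ be a corner within distance $O(r)$. Each 3-arc in this region is at most a bounded multiple of either of its neighbours. So, outside a set of $\log R$ of bounded measure, the semicircle of radius $R$ about $y$ has an endpoint at which $f=0$.

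Let $\varphi(\log R)$ be the angular $L^2$ norm of $f$ on this semicircle. By the one-dimensional Poincaré inequality, the integral of $\varphi^2$ outside the exceptional set is at most $4\mathcal E(f)$. Also $\|\varphi'\|_2^2\le\mathcal E(f)$ and $\sup\varphi^2\le2\|\varphi\|_2\|\varphi'\|_2$. It follows that
$$\int f^2|\zeta-y|^{-2}=\|\varphi\|_2^2\lesssim\mathcal E(f).$$

Summing over $y$ and using (6.2), we get $\int mf^2\le\frac12\mathcal E(f)$. For a cutoff function $\chi$,
$$\mathcal E(\chi x_4)=\int m\chi^2x_4^2+\int|\nabla\chi|^2x_4^2,\qquad\text{so}\qquad \mathcal E(\chi x_4)\le2\int|\nabla\chi|^2x_4^2.$$
Choose $\nabla\chi$ supported away from the limit points of the valleys. Then the harmonic limit of $x_4/v(r)$ has locally finite energy, so its singularities are removable. It is positive and vanishes on $\mathbb R$, so it equals $\operatorname{Im}\zeta$. Thus $v(2r)/v(r)\to2$.

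These two limits hold for every such sequence $r$. Iterating them, and using Harnack's inequality for boundedly many steps at both ends, gives
$$u(d)\lesssim(d/\ell)^{1/3}u(\ell),\qquad v(d)\gtrsim(d/\ell)^{2/3}v(\ell).$$
Together with (7.4) this proves (7.6).

*Step 5: contradiction.* By Claim (a), the blow-up principle applies at $c$ at scale $d$. In the new picture it gives $d\alpha_c^2\asymp u(d)^2$ and $d\beta_c^2\asymp v(d)^2$. So by (7.6),
$$d\,|\alpha_c^2-\beta_c^2|\asymp v(d)^2\gg v(\ell)^2>0.$$
If neither arc at $c$ is active, (7.2) says that the left side is zero. Otherwise, by Claim (b), (7.2) and (7.5), the left side is comparable to $\delta|\rho_c|\lesssim\delta s\lesssim v(\ell)^2$. Both cases are contradictions. ∎

## 8. The mountain pass

Fix a smooth invariant area form $\mu$ on $S$. Choose invariant metrics $g_t$ with area form $\mu$ that depend smoothly on the corner positions $t$ and have the corresponding conformal classes. They can be built from diffeomorphisms of the disc that are rotations near each corner. Let $\mathcal E_t$ be the Dirichlet energy of $g_t$.

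Following Nadirashvili–Sire [NS], we truncate the densities. Let $\mathcal M_L$ be the set of invariant $m$ with $0\le m\le L$ and $\int m\,d\mu=1$, with the weak-$*$ topology. On the compact convex set $\mathcal Y=\mathcal K_\delta\times\mathcal M_L$, let $F(t,m)$ be $\lambda_1(m)$ computed with $\mathcal E_t$.

**First eigenfunctions.** Suppose a first eigenfunction $f$ is odd under $R_3$ and either even or odd under $R_4$. Extend $|f|$ from $D$ oddly under $R_3$ and evenly under $R_4$. This function has mean zero and the same Rayleigh quotient, so it is a first eigenfunction. By the strong maximum principle it is positive inside $D$ and on the open 4-arcs.

Hence no first eigenfunction is odd under both reflections. Those that are odd under exactly one have constant sign in $D$, and each of these two types spans at most a line.

Apply Hersch's inequality to the double cover $S\to S^2$. One coordinate of the balanced map is odd under both reflections, so the inequality is strict:
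$$F<16\pi.\tag{8.1}$$

**Critical points.** For $y=(t,m)$, let $\mathcal P(y)$ be the set of first eigenfunctions with $\int f^2m=1$. These are uniformly bounded in $W^{2,p}$ for every $p<\infty$. So $F$ is continuous, and $\{(y,f):f\in\mathcal P(y)\}$ is compact in $\mathcal Y\times C^1(S)$. For $y'=(t',m')$ put
$$dF_{y,f}(y'-y)=\partial_t\mathcal E_t(f)\cdot(t'-t)-F(y)\int f^2(m'-m)\,d\mu .$$

Along a segment in $\mathcal Y$, $F$ is Lipschitz, and it is touched from above by the Rayleigh quotients of its first eigenfunctions. So its derivative is given almost everywhere by $dF_{\cdot,f}$, for any such $f$.

Call $y$ *critical* if there is no $y'\in\mathcal Y$ with $dF_{y,f}(y'-y)>0$ for all $f\in\mathcal P(y)$. Maxima are critical.

Suppose the level $\{F=c\}$ contains no critical point. A partition of unity gives $\eta>0$ and a continuous map $y\mapsto y'(y)$ with $dF_{y,f}(y'-y)\ge\eta$ whenever $|F(y)-c|\le\eta$. Move a short way from $y$ towards $y'(y)$, with a cutoff. This gives a continuous self-map of $\mathcal Y$ that is the identity where $|F-c|\ge\eta$ and sends $\{F\ge c-\eta'\}$ into $\{F\ge c+\eta'\}$ for some $\eta'>0$. Here $\eta$ may be taken arbitrarily small. So the mountain pass principle holds for $F$.

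**Proposition 8.1.** *Let $c_0>0$ and $\delta<\delta_0(c_0)$. If $L$ is large enough, every critical point $(t,m)$ with $F\ge c_0$ is the conformal class and normalized area measure of a surface in $\mathcal S_g$ of area $F/2$.*

*Proof. Step 1: the Euler–Lagrange equation.* The first eigenspace is finite-dimensional. By the separation theorem, a convex combination $\sum c_i\,dF_{y,f_i}$ is nonpositive on $\mathcal Y-y$. Split the functions $\sqrt{c_i}f_i$ into their symmetry types, and combine proportional components. This gives an admissible map $X$ by first eigenfunctions with two properties:

* $\partial_t\mathcal E_t(X)\cdot(t'-t)\le0$ for all $t'\in\mathcal K_\delta$;
* $m$ minimizes $\int|X|^2m'$ over $m'\in\mathcal M_L$.

By the second property there is a threshold $\kappa$ with $m=L$ on $\{|X|^2<\kappa\}$ and $m=0$ on $\{|X|^2>\kappa\}$. The latter set is not all of $S$, and $|X|^2$ is subharmonic on it. So it is empty.

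Scale $X$ so that $\kappa=1$, and replace $m$ and $L$ by $Fm$ and $FL$. Then
$$\Delta X+mX=0,\qquad|X|\le1,\qquad m=L\ \text{ on }\ O=\{|X|<1\}.$$
Outside $\overline O$, $X$ is a harmonic map into the sphere with $m=|\nabla X|^2$.

*Step 2: $O$ is empty for large $L$.* Suppose not, along a sequence $L\to\infty$, and let $m$ converge weakly.

First we show that every limit $p$ of points $p_L\in O$ is an atom of the limit measure. If it is not, rescale about $p_L$ by $\sqrt L$. The rescaled densities lie in $[0,1]$ and tend to $0$ in $L^1_{loc}$. So $X$ converges in $C^1_{loc}$ to a bounded harmonic function on the plane, that is, to a constant. This constant has norm one, since otherwise the rescaled density would equal $1$ on the unit ball.

Thus $w=1-|X|^2$ tends to $0$. Also $w(0)>0$, and $\Delta w=2|X|^2-2|\nabla X|^2\ge1$ on $\{w>0\}\cap B_1$. The function $w-|z|^2/8$ then violates the maximum principle on that set.

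So the limit measure has an atom $p$. As before, a logarithmic cutoff shows that the limit is a single Dirac mass. By invariance $p$ is a corner, and $O$ shrinks to $p$.

Realize $D$ as the upper half-plane with $p=\infty$. The other $2n-1$ corners $y_j$ have distinct limits, because $\delta$ is fixed. Since $mX\cdot dX=LX\cdot dX$ almost everywhere, $X$ is stationary for $\int|\nabla X|^2+L(1-|X|^2)$ under diffeomorphisms of $S$.

Let $v$ be $\partial_\zeta$ or $\zeta\partial_\zeta$. Both lift smoothly to $S$ near $p$, with divergence $0$ and $-1$ at $p$ respectively. Apply stationarity to $\chi v$, where $\chi=1$ near $p$ and $\chi=0$ near the other corners. Since $v$ is conformal, (6.1) for $(1-\chi)v$ gives
$$\pi\sum\rho_jv(y_j)=\int_OL(1-|X|^2)\operatorname{div}v\;d\mu .$$
With $\omega=\pi^{-1}\int_OL(1-|X|^2)\,d\mu>0$, this reads
$$\textstyle\sum\rho_j=o(\omega),\qquad\sum y_j\rho_j=-(1+o(1))\,\omega .$$

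In particular $x_3$ and $x_4$ are not both zero. Divide them by the value of $x_3+x_4$ at $\zeta=i$, and apply the blow-up principle. The harmonic limits satisfy $\sum\rho_j=0$ and $\sum y_j\rho_j\le0$. This contradicts Lemma 6.1.

*Step 3: the minimal surface.* Now $X$ is an eigenmap of energy $F$. By (6.1) and Step 1 it satisfies (7.1). Proposition 7.1 shows that all forces vanish. So the Hopf differential descends to a holomorphic quadratic differential on the sphere $S/\langle R_3R_4\rangle$, and it is zero.

Thus $X$ is a branched minimal immersion. Its area $F/2$ is less than $8\pi$ by (8.1). By the monotonicity formula it has no branch points and no double points [LY].

Since $dZ=0$ at the corners, both $x_3$ and $x_4$ are nonzero. By Courant's theorem and Lemma 2.1, the $R_4$-even first eigenfunctions span at most three dimensions. So the components of $Z$ span at most two. After a rotation, $X(S)\in\mathcal S_g$. ∎

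**Proof of Theorem B.** By Lemma 3.2 it suffices to show that all elements of $\mathcal S_g$ are congruent. Closed embedded minimal surfaces of fixed genus in $S^3$ form a smoothly compact set [ChS]. So some $\Sigma\in\mathcal S_g$ has least area.

Suppose $\Sigma'\in\mathcal S_g$ is not congruent to $\Sigma$. By Lemma 3.1 their classes in $\mathcal T$ differ. Let $y_0,y_1$ be their corner positions and normalized area densities. By Theorem D,
$$F(y_0)=2|\Sigma|\le F(y_1).$$

Fix a path of corner positions and smooth positive densities from $y_0$ to $y_1$, and let $c_0>0$ be the minimum of $F$ along it. Choose $\delta<\delta_0(c_0)$ and then $L$ so that $\mathcal Y$ contains this path and Proposition 8.1 applies. Let
$$c=\sup_\gamma\min_\gamma F\ge c_0,$$
where $\gamma$ ranges over the paths in $\mathcal Y$ from $y_0$ to $y_1$.

Every such path crosses $\partial U$ in $\mathcal T$, where $U$ is a small ball from Proposition 5.1. Hence $c<2|\Sigma|$. By the mountain pass principle $c$ is a critical value. Proposition 8.1 then gives an element of $\mathcal S_g$ with area $c/2<|\Sigma|$, a contradiction. ∎

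**Proof of Theorem A.** By [R] the mirror cuts $\Sigma$ into two connected halves. If they have genus $h$ and $k$ boundary curves, then $2=2h+k-1$. So $k>1$ forces $k=3$ and $h=0$. Thus $\Sigma$ is a doubling. Every genus two Riemann surface is hyperelliptic, so Theorem B applies. The free boundary formulation is equivalent by reflection across the boundary of the hemisphere. ∎

**Proof of Corollary C.** Let $c_0$ be the value of $\lambda_1\cdot\mathrm{Area}$ for the given metric. Choose $\delta$ and $L$ so that $\mathcal Y$ contains this metric and Proposition 8.1 applies. Every maximum of $F$ on $\mathcal Y$ is critical. By Proposition 8.1 and Theorem B it is the normalized metric of $\xi_{g,1}$. This gives both the inequality and the equality case. ∎

## References

[A] F. Almgren, Some interior regularity theorems for minimal surfaces and an extension of Bernstein's theorem, *Ann. of Math.* 84 (1966).

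[B] S. Brendle, Embedded minimal tori in $S^3$ and the Lawson conjecture, *Acta Math.* 211 (2013).

[C] S.-Y. Cheng, Eigenfunctions and nodal sets, *Comment. Math. Helv.* 51 (1976).

[CG] O. Chodosh, M. Gianocca, preprint on genus zero free boundary minimal surfaces in the ball (2026).

[ChS] H. I. Choi, R. Schoen, The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature, *Invent. Math.* 81 (1985).

[CS] J. Choe, M. Soret, First eigenvalue of symmetric minimal surfaces in $S^3$, *Indiana Univ. Math. J.* 58 (2009).

[CSW] A. Carlotto, M. B. Schulz, D. Wiygul, Infinitely many pairs of free boundary minimal surfaces with the same topology and symmetry group, arXiv:2205.04861.

[EP] J. M. Espinar, J. Pérez, Genus two embedded minimal surfaces in $S^3$ with bidihedral symmetry, preprint (2025).

[FS] A. Fraser, R. Schoen, Sharp eigenvalue bounds and minimal surfaces in the ball, *Invent. Math.* 203 (2016).

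[KKMS] M. Karpukhin, R. Kusner, P. McGrath, D. Stern, Embedded minimal surfaces in $\mathbb S^3$ and $\mathbb B^3$ via equivariant eigenvalue optimization, arXiv:2402.13121.

[KLW] R. Kusner, Y. Lü, P. Wang, The Willmore problem for surfaces with symmetry, preprint (2024).

[KM] R. Kusner, P. McGrath, On Steklov eigenspaces for free boundary minimal surfaces in the unit ball, *Amer. J. Math.* 146 (2024).

[KPS] H. Karcher, U. Pinkall, I. Sterling, New minimal surfaces in $S^3$, *J. Differential Geom.* 28 (1988).

[KW] N. Kapouleas, D. Wiygul, The Lawson surfaces are determined by their symmetries and topology, *J. Reine Angew. Math.* 786 (2022).

[L] H. B. Lawson, Complete minimal surfaces in $S^3$, *Ann. of Math.* 92 (1970).

[LY] P. Li, S.-T. Yau, A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces, *Invent. Math.* 69 (1982).

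[MR] S. Montiel, A. Ros, Minimal immersions of surfaces by the first eigenfunctions and conformal area, *Invent. Math.* 83 (1986).

[N] J. C. C. Nitsche, Stationary partitioning of convex bodies, *Arch. Rational Mech. Anal.* 89 (1985).

[NS] N. Nadirashvili, Y. Sire, Conformal spectrum and harmonic maps, *Mosc. Math. J.* 15 (2015).

[PZ] D. Parise, J. J. Zhu, Uniqueness of free boundary minimal annuli, arXiv:2609.17512.

[R] A. Ros, A two-piece property for compact minimal surfaces in a three-sphere, *Indiana Univ. Math. J.* 44 (1995).

[SU] J. Sacks, K. Uhlenbeck, The existence of minimal immersions of 2-spheres, *Ann. of Math.* 113 (1981).
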